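# Landau–Ginzburg models of Dubrovin–Zhang form and five-dimensional instanton counting: Dynkin types D and E

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nekrasov's conjecture predicts that the instanton partition function of pure five-dimensional gauge theory is governed by the relativistic Toda chain and hence, for a simply laced gauge group, by a Dubrovin–Zhang Frobenius manifold. We prove this to all instanton orders in types $D_\ell$, $E_6$, $E_7$ and $E_8$, with the instanton moduli space taken in its Coulomb branch model. The free energy has a limit as the equivariant parameters vanish. This limit is computed by one contour integral on the spectral curve, and its derivatives are the dual periods. As a corollary, the instanton expansion of the prepotential converges.

## 1. Introduction

Frobenius manifolds were devised by Dubrovin as the geometry behind the WDVV equations [Dub96]. An important family, due to Dubrovin and Zhang [DZ98], lives on orbit spaces of extended affine Weyl groups. Brini and van Gemst [Bri20, BvG22] gave these manifolds one-dimensional Landau–Ginzburg models, in which the superpotential $\lambda$ enters a characteristic polynomial through the shift of one fundamental character. Proserpio and van Gemst [PvG26] have since classified the other admissible shifts in type $A$. They close by asking for the enumerative meaning of such models.

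For the canonical shift, gauge theory predicts an answer, and this prediction is one of the origins of the construction (see the introduction of [PvG26]). Nekrasov proposed that the Seiberg–Witten curve of pure five-dimensional Yang–Mills theory on a circle is a relativistic Toda spectral curve [Nek98]. He later conjectured that the prepotential defined by its periods is the leading term of a generating function of characters of instanton moduli spaces [Nek03]. In the types considered here the curve is $\lambda=\zeta+Q/\zeta$, so the conjecture says that periods of Dubrovin–Zhang manifolds count instantons. This form of it appears in [BvG22, §1.2.2] and was tested at low instanton number by Brini and Osuga [BO22].

The four-dimensional conjecture is a theorem for $SU(N)$ [NO06, NY05a] and for every simple group [BE06]. In five dimensions it is known for $SU(N)$ [NO06, NY05b, GNY09]. Those proofs rely on the ADHM construction, as do the saddle-point arguments for other classical groups [NS04]. To our knowledge, there has been no proof in five dimensions outside type $A$.

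We treat types $D$ and $E$ uniformly. As the $k$-instanton moduli space we take the Coulomb branch of the framed affine Dynkin quiver [BFN18], whose character is the monopole formula of [CFHM14]. This variety is the Uhlenbeck space in type $A$ [NT17]. The same identification is expected in types $D$ and $E$ [BFN19], but we neither use nor prove it. Our theorems are unconditional for the Coulomb branch partition function.

### 1.1. Main results

Let $\mathfrak R$ be a root system of type $D_\ell$, $E_6$, $E_7$, $E_8$ or $A_{2r-1}$, with Cartan subalgebra $\mathfrak h$ and fundamental characters $\chi_1,\dots,\chi_\ell$. Let $\bar k$ be the trivalent node, or the middle node in type $A$. The canonical shift defines a multivalued function $X(w,\lambda)\in\mathfrak h$ by

$$\chi_j(\exp X)=w_j+\delta_{j\bar k}\,\lambda,\qquad j=1,\dots,\ell. \tag{1.1}$$

Put $\lambda=\zeta+Q/\zeta$. The Seiberg–Witten differential is $X\,d\zeta/\zeta$, and its $A$-period is

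$$a=\frac1{2\pi i}\oint X\,\frac{d\zeta}{\zeta}.$$

Let $Z(\epsilon_1,\epsilon_2,a;Q)$ be the instanton partition function (Section 2.3). In the first part of the paper we compute its leading term.

**Theorem 1.1** (= Theorems 3.4 and 4.5). *For generic $a$, every coefficient of the $Q$-series $\epsilon_1\epsilon_2\log Z$ is holomorphic at $\epsilon_1=\epsilon_2=0$. The value $F^{\rm inst}(a,Q)$ of the series at this point satisfies*

$$Q\,\partial_QF^{\rm inst}=\frac12(a,a)-\frac1{4\pi i}\oint (X,X)\,\frac{d\zeta}{\zeta}.$$

*In particular, $F^{\rm inst}$ converges for small $Q$ whenever $\exp a$ is regular.*

This is a five-dimensional form of Matone's relation [Mat95]. In the second part we turn to the dual periods. Each path $\gamma$ to a branch point of $X$ determines a vanishing affine root $(\alpha,X)-2\pi i m$ and a dual period $a^D_\gamma$ (Section 2.2).

**Theorem 1.2** (= Theorem 6.4). *Let*

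$$F=-\frac12(a,a)\log Q-\sum_{\rho\in\mathfrak R}\mathrm{Li}_3\big(e^{(\rho,a)}\big)+F^{\rm inst}.$$

*For every $\gamma$, we have $a^D_\gamma=\partial_\alpha F+2\pi i m\log Q$, up to an affine function of $a$ that is independent of $Q$.*

Thus $F$ is the Seiberg–Witten prepotential. The remaining simply laced groups, $SU(2r+1)$, are covered by the works cited above.

As in Braverman and Etingof's four-dimensional proof [BE06], we read off the prepotential from a pole of an affine Whittaker function. Their differential equation is replaced by the fermionic recursion of [FFJMM09, BF14]. We show that its classical limit expresses the conjugacy of a Toda Lax operator to a fixed torus element of an affine Kac–Moody group. The pole then comes from the central extension, and can be computed in the Heisenberg subalgebra.

### 1.2. Organisation of the paper

Section 2 defines the periods and the partition function. Section 3 establishes the semiclassical limit, and Section 4 expresses it through the spectral curve. Section 5 contains examples. The dual periods are computed in Section 6, and Section 7 lists open questions.

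## 2. Background

Let $G$ be the simply connected group of type $\mathfrak R$, with Lie algebra $\mathfrak g$, maximal torus $T$, Weyl group $W$ and fundamental weights $\omega_j$. We identify $\mathfrak h$ with $\mathfrak h^*$ by the form for which roots have norm $2$. An *affine root* is a function $\beta(X)=(\alpha,X)-2\pi i m$ with $\alpha\in\mathfrak R$ and $m\in\mathbb Z$. Its zero set is a *mirror*.

### 2.1. Frobenius manifolds from extended affine Weyl groups

Put $d_j=(\omega_j,\omega_{\bar k})/(\omega_{\bar k},\omega_{\bar k})>0$. The Dubrovin–Zhang manifold has coordinates $\sigma$ and $\tilde\chi_j=e^{d_j\sigma}\chi_j(\exp X)$, where $(X,\sigma)\in\mathfrak h\oplus\mathbb C$.

**Theorem 2.1**([DZ98, §2]). *There is a unique Frobenius structure $(\eta,\circ,e,E)$ of charge one with the following properties. It is generically semisimple.*

1. *The unit is $e=\partial/\partial\tilde\chi_{\bar k}$, and the Euler field is $E=\partial_\sigma$ at fixed $X$.*
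2. *The intersection form is $g=(dX,dX)+\mathrm{const}\cdot d\sigma^2$.*
3. *There are flat coordinates $t^1,\dots,t^\ell$ of degrees $d_j$, and $t^{\ell+1}=\sigma$. The $t^j$ with $j\le\ell$ and the structure constants are polynomials in the $\tilde\chi_j$ and a positive power of $e^\sigma$.*

*Moreover, the determinant of $\mathcal U=E\circ$ is a non-zero constant multiple of $e^{2\sigma\sum d_j}\prod_{\rho>0}\sinh^2\frac{(\rho,X)}2$.*

The flat coordinates of $g$ satisfy the Gauss–Manin system [Dub96, Dub04]

$$\partial_i\partial_jf=\sum_kc_{ij}^k\,\partial_k(ef),\qquad \partial_i=\partial/\partial t^i. \tag{2.1}$$

If $\nabla$ is the connection of $\eta$, any solution of (2.1) satisfies, for every vector field $v$,

$$v(Ef)=(\nabla_vE)f+(E\circ v)(ef). \tag{2.2}$$

The function (1.1) is the restriction of $X$ to the line $t+\lambda e$ through the point $t$ with $\tilde\chi=w$ and $\sigma=0$.

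**Lemma 2.2.** *For generic $w$ the following hold.*

1. *$X(w,\cdot)$ has $\ell+1$ branch points $\lambda_j$. At each of them it is holomorphic in $\sqrt{\lambda-\lambda_j}$, and the local monodromy is the reflection in a mirror.*
2. *There is $\kappa>0$ such that $\partial X/\partial w_j=O(|\lambda|^{-\kappa})$ as $\lambda\to\infty$, for all $j$.*
3. *The roots of the reflections along a distinguished system of paths span $\mathfrak h$.*

*Proof.* (1) The polynomial $\det(\mathcal U+\lambda)$ has $\ell+1$ simple zeros, so the line meets the discriminant transversally at smooth points. Locally, $\mathfrak h\to T/W$ is the quotient by a finite reflection group. The discriminant of such a group is smooth only when the group has order two.

(2) Let $\xi_i=\partial_iX$ along the line, and put $d_{\ell+1}=0$. Since $EX=0$, equation (2.2) gives $\lambda\xi_i'=-d_i\xi_i+O(|\lambda|^{-1}\|\xi\|)$. Hence $\xi$ is bounded, and then $\xi_i=O(|\lambda|^{-\kappa})$ for $i\le\ell$. Each $\partial/\partial w_j$ is a combination of these $\partial_i$ with coefficients independent of $\lambda$.

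(3) Suppose $v\neq0$ is orthogonal to all these roots. Then $(v,\partial_\lambda X)$ is entire and tends to zero, so it vanishes, for all $w$ in an open set. The $W$-invariant meromorphic vector field $\partial/\partial\chi_{\bar k}$ on $\mathfrak h$ is thus orthogonal to $v$, and therefore to $Wv$. So it vanishes, which is absurd. ∎

### 2.2. Spectral curves and their periods

Fix a branch of $X$ with $\exp X(w,0)$ regular, and let $Q$ be small. Near the circle $|\zeta|=|Q|^{1/2}$,

$$X(w,\zeta+Q/\zeta)=a+\sum_{k\ge1}X_k\,(\zeta^k+Q^k\zeta^{-k}),\qquad X_k=\sum_{m\ge0}\frac{Q^m\,\partial_\lambda^{2m+k}X(w,0)}{m!\,(m+k)!}, \tag{2.3}$$

where $a=X_0$. Since $a=X(w,0)+O(Q)$, we may use $(a,Q)$ as coordinates. Define

$$\mathcal E(a,Q)=\sum_{k\ge1}Q^k(X_k,X_k)=\frac1{4\pi i}\oint(X,X)\frac{d\zeta}{\zeta}-\frac12(a,a). \tag{2.4}$$

This function is holomorphic near $Q=0$.

Now let $w$ be generic. Let $\gamma$ be a path in $|\zeta|\ge|Q|^{1/2}$ from $\sqrt Q$ to a branch point $\zeta_\gamma$, and let $\beta$ be an affine root that vanishes at its end. The *dual period* is

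$$a^D_\gamma=2\int_\gamma\beta(X)\,\frac{d\zeta}{\zeta}. \tag{2.5}$$

The integral of $X\,d\zeta/\zeta$ from $Q/\zeta_\gamma$ to $\zeta_\gamma$, and back on the reflected sheet, is $a^D_\gamma\,\alpha$. For a weight $\omega$, the function $\mu=e^{(\omega,X)}$ is the coordinate on the Landau–Ginzburg curve of [BvG22]. The $\omega$-component of our differential is the usual $\log\mu\;d\log\zeta$.

### 2.3. The instanton partition function

Label the affine Dynkin diagram by $0,\dots,\ell$. Let $C$ be its Cartan matrix, $\Lambda$ its root lattice, $\Lambda_+$ the non-negative cone, and $\delta=\sum\delta_i\alpha_i$ the null root. Write $\bar n\in\mathfrak h$ for the image of $n\in\Lambda$ modulo $\delta$. Put

$$q_j=e^{\epsilon_j},\qquad q=q_1q_2,\qquad (q)_n=\prod_i\prod_{r=1}^{n_i}(1-q^r).$$

Consider collections $m=(m_{i,r})$ of integers, with $1\le r\le k\delta_i$, up to permutations of $r$ for each $i$. Let $l_s\in\Lambda_+$ count the entries equal to $s$, and let $|m|=\sum_s s\,l_s$. With the first sum running over the edges of the diagram, put

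$$2\Delta(m)=\sum_{i-j}\sum_{r,r'}|m_{i,r}-m_{j,r'}|-2\sum_i\sum_{r<r'}|m_{i,r}-m_{i,r'}|+\sum_r|m_{0,r}|.$$

The character of the Coulomb branch with dimension vector $k\delta$ and one framing at the node $0$ is [CFHM14, BFN18]

$$Z_k=\sum_m\frac{q^{\Delta(m)}\,(q_1/q_2)^{|m|_0/2}\,e^{(a,\overline{|m|})}}{\prod_s(q)_{l_s}}. \tag{2.6}$$

The partition function is $Z=\sum_{k\ge0}Z_kQ^k$.

## 3. The semiclassical limit

Introduce formal variables $x_0,\dots,x_\ell$, and set $Q=x^\delta$ and $\vartheta_i=x_i\partial/\partial x_i$. For parameters $(a,\varepsilon,\hbar)$, write $q=e^\hbar$, $z^n=e^{(a,\bar n)+\varepsilon n_0}$ and $z_i=z^{\alpha_i}$. Define

$$J(x;a,\varepsilon,\hbar)=\sum_{n_1\ge n_2\ge\cdots}x^{n_1}\prod_{s\ge1}\frac{q^{(n_s,n_s)/2}z^{n_s}}{(q)_{n_s-n_{s+1}}},\qquad \Phi(x)=\sum_{n\in\Lambda_+}\frac{x^n}{(q)_n}.$$

The first sum runs over eventually vanishing sequences in $\Lambda_+$. Separating its first factor gives the fermionic recursion

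$$J=\mathsf D(\Phi J),\qquad \mathsf D\,x^n=q^{(n,n)/2}z^n\,x^n. \tag{3.1}$$

This determines the coefficients of $J$ as rational functions of $q$ and $z$.

**Lemma 3.1.** *With $\hbar=\epsilon_1+\epsilon_2$, the function $Z_k$ is the coefficient of $x^{k\delta}$ in*

$$J(x;a,\epsilon_1,\hbar)\,\Phi(x)\,J(x;-a,\epsilon_2,\hbar).$$

*Proof.* The distance between two integers is the number of half-integers separating them. For $s\ge1$, let $n=n_s$ count the entries of $m$ that are at least $s$. The half-integer $s-\frac12$ contributes $-(n,k\delta-n)+n_0=(n,n)+n_0$ to $2\Delta$. The same holds for the negative entries. Since $q^{1/2}(q_1/q_2)^{\pm1/2}$ equals $q_1$ or $q_2$, the positive, zero and negative entries of $m$ give the three factors. All sums converge $q^{1/2}$-adically, because $(n,n)+n_0\ge1$ for non-zero $n\in\Lambda_+$. ∎

Fix $a^0\in\mathfrak h$ such that $e^{(a^0,\bar n)}\ne1$ whenever $\bar n\neq0$. Let $\mathcal O$ be the ring of holomorphic germs in $(a,\varepsilon,\hbar)$ at $(a^0,0,0)$. By Euler's identity, $\Phi=e^{\mathsf L/\hbar}$, where

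$$\mathsf L=\sum_i\sum_{r\ge1}\frac{\hbar\,x_i^r}{r(1-q^r)}\in\mathcal O[[x]],\qquad \vartheta_i\mathsf L\big|_{\hbar=0}=\log(1-x_i).$$

**Proposition 3.2.** *The series $S=\hbar\log J$ has the form*

$$S=\varepsilon^{-1}\varphi(Q)+S',$$

*where $\varphi\in Q\,\mathcal O[[Q]]$, and $S'\in\mathcal O[[x]]$ contains no power of $Q$.*

*Proof.* The stability of this kind of exponential form under Gaussian operators is familiar (compare [KoS11]). Define $R^s$ by

$$e^{R^s/\hbar}=\exp\Big(\frac{s\hbar}2\sum C_{ij}\vartheta_i\vartheta_j\Big)\,e^{(S+\mathsf L)/\hbar}.$$

Then

$$\partial_sR^s=\frac12\sum_{i,j}C_{ij}\big(\vartheta_iR^s\,\vartheta_jR^s+\hbar\,\vartheta_i\vartheta_jR^s\big), \tag{3.2}$$

and (3.1) says that $S(x)=R^1(zx)$. The coefficient of $x^n$ in (3.2) is

$$\partial_sR_n=\frac\hbar2(n,n)R_n+\frac12\sum_{m+m'=n}(m,m')R_mR_{m'}.$$

Multiples of $\delta$ do not contribute to the last sum. Solving these equations inductively gives

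$$\big(z^{-n}-q^{(n,n)/2}\big)S_n=q^{(n,n)/2}\,\mathsf L_n+P_n.$$

Here $P_n$ is a polynomial in the $S_m+\mathsf L_m$ with $m<n$ and $m\notin\mathbb Z\delta$, and its coefficients are entire in $\hbar$. The factor on the left is a unit of $\mathcal O$ if $n\notin\mathbb Z\delta$, and equals $e^{-k\varepsilon}-1$ if $n=k\delta$. The claim follows by induction. ∎

Let $\mathcal O_0=\mathcal O/\hbar\mathcal O$, with fraction field $\mathbb K$. A bar over a series will denote its value at $\hbar=0$.

**Proposition 3.3.** *The series $y_i=\exp(\vartheta_i\bar S)$ form the unique solution in $1+(x)\mathbb K[[x]]$ of*

$$(1-x_i')\,y_i(x')=y_i(x),\qquad\text{where}\quad x_i'=z_ix_i\prod_jy_j(x)^{C_{ij}}. \tag{3.3}$$

*Moreover, $\bar S(x;a,\varepsilon)+\bar S(x;-a,-\varepsilon)+\bar{\mathsf L}=0$.*

*Proof.* At $\hbar=0$, equation (3.2) implies that $p_i^s=\vartheta_i\bar R^s$ satisfies $\partial_sp_i=\sum_j(Cp)_j\,\vartheta_jp_i$. By the method of characteristics, $p^s(x)=p^0\big(x\,e^{sCp^s(x)}\big)$. Now $p^0_i=\log\big((1-x_i)y_i\big)$ and $p_i^1(zx)=\log y_i(x)$, which gives (3.3).

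Take logarithms in (3.3). The coefficient of $x^n$ in $\log y_i$, multiplied by $z^n-1\neq0$, is determined by lower coefficients. This proves uniqueness.

Put $\tilde y_i=\big((1-x_i)y_i\big)^{-1}$. Then $\tilde y(x')=y(x)^{-1}$, and therefore

$$x_i=z_i^{-1}x_i'\prod_j\tilde y_j(x')^{C_{ij}},\qquad (1-x_i)\,\tilde y_i(x)=\tilde y_i(x').$$

So $\tilde y$ solves (3.3) with $z^{-1}$ in place of $z$. The last identity follows from uniqueness. ∎

Write $\varphi_0(a,Q)$ for the value of $\varphi$ at $\varepsilon=\hbar=0$.

**Theorem 3.4.** *The coefficients of $\epsilon_1\epsilon_2\log Z$ are holomorphic at $(a,\epsilon_1,\epsilon_2)=(a^0,0,0)$, and $F^{\rm inst}=\varphi_0$.*

*Proof.* The product in Lemma 3.1 is $e^{N/\hbar}$, where

$$N=S(a,\epsilon_1,\hbar)+S(-a,\epsilon_2,\hbar)+\mathsf L,\qquad \hbar=\epsilon_1+\epsilon_2.$$

By Proposition 3.3, $N$ vanishes on $\epsilon_1+\epsilon_2=0$. If $n\notin\mathbb Z\delta$, the coefficient $N_n$ is holomorphic, and hence so is $N_n/\hbar$.

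The remaining part of $N$, multiplied by $\epsilon_1\epsilon_2$, is

$$\epsilon_2\,\varphi(Q;a,\epsilon_1,\hbar)+\epsilon_1\,\varphi(Q;-a,\epsilon_2,\hbar).$$

It equals $\hbar\,\Psi(Q)$ for a series $\Psi$ with holomorphic coefficients. Comparing the terms linear in $\epsilon_2$ shows that $\Psi=\varphi_0$ at $\epsilon_1=\epsilon_2=0$.

Multiplication by a series in $Q$ commutes with extracting the powers of $Q$. Hence $Z$ is $e^{\Psi/\epsilon_1\epsilon_2}$ times a series with holomorphic coefficients and constant term $1$. ∎

**Remark 3.5.** The series $\Phi J$ is the scalar product of Whittaker vectors for the quantum affine algebra [FFJMM09]. Proposition 3.2 shows that $\hbar\varepsilon\log(\Phi J)$ also tends to $\varphi_0$. Our results therefore give the $q$-analogue of the Whittaker-vector form of the theorem in [BE06].

## 4. Spectral curves from the partition function

The map in (3.3) is a Q-system. Its realisation by refactorising a Lax operator goes back to [Sur90, HKKR00, Wil15]. We use it in the centrally extended loop group, with the loop rotation included.

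### 4.1. The Lax operator

Let $\hat{\mathfrak g}=\mathfrak g[\zeta^{\pm1}]\oplus\mathbb CK$, with cocycle $j\,\delta_{j+k,0}(A,B)K$ on the pair $A\zeta^j$, $B\zeta^k$. Let $e_i,f_i,h_i$ be its Chevalley generators, so that $K=\sum\delta_ih_i$.

Take formal variables $b_i,c_i$, and set $x_i=-b_ic_i$. Consider the formal sums $\sum b^mc^{m'}A_{m,m'}$ without constant term, where $A_{m,m'}\in\hat{\mathfrak g}\otimes\mathbb K$ has weight $m-m'$. They form a pronilpotent Lie algebra, and we let $\mathcal N$ be its group. Let $z$ be the automorphism that multiplies weight $n$ by $z^n$. We work in $\mathcal N\rtimes\langle z\rangle$, and *conjugate* means conjugate by $\mathcal N$.

**Lemma 4.1.** *Let $U\in\mathcal N$.*

1. *$Uz$ is conjugate to a unique element $e^{\mathsf h}z$ with $\mathsf h$ of weight zero.*
2. *If $U$ has coefficients in $\mathcal O_0$, then $Uz$ is conjugate over $\mathcal O_0$ to some $e^{H}z$, where $H$ has coefficients in $(\mathfrak h[\zeta^{\pm1}]\oplus\mathbb CK)\otimes\mathcal O_0$.*

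*Proof.* If $V$ has lowest degree $d$ in $(b,c)$, conjugation by $e^V$ changes $\log U$ by $(1-z)V$ modulo degree $d+1$. The factor $1-z^n$ is invertible in $\mathbb K$ for $n\ne0$, and in $\mathcal O_0$ for real roots $n$. Both existence statements follow by induction on the degree.

For uniqueness, write a conjugating element as $e^Ve^{V_0}$, where $V_0$ has weight zero and $V$ has no component of weight zero. The factor $e^{V_0}$ commutes with $e^{\mathsf h}z$. If $V\neq0$, its lowest term creates a component of non-zero weight. Hence $V=0$. ∎

We call $\mathsf h$ the *normal form* of $Uz$. The affine diagram is bipartite; write its nodes as $I_+\sqcup I_-$, and order them with $I_+$ first. For $y_i\in1+(x)\mathbb K[[x]]$, define

$$L(b,c,y)=\prod_i\big(e^{b_ie_i}e^{c_if_i}\big)\cdot\prod_iy_i^{h_i}\cdot z. \tag{4.1}$$

**Proposition 4.2.** *$L(b,c,y)$ is conjugate to $z$ if and only if $y_i=\exp(\vartheta_i\bar S)$ for all $i$.*

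*Proof.* The coefficient of $x^n$ in the normal form is $\sum_i(\log y_i)_nh_i$, plus terms that depend only on coefficients of $y$ of lower degree. So there is exactly one $y(x)$ with vanishing normal form. We show that it satisfies (3.3).

Since $e_i$ commutes with $f_j$ for $i\ne j$, the first product in (4.1) equals $\prod e^{b_ie_i}\prod e^{c_if_i}$. Conjugate the block $\prod e^{b_ie_i}$ to the right end of $L$, and move it back past $\prod y_i^{h_i}\cdot z$. The result is

$$\prod_i\big(e^{c_if_i}e^{b_i^*e_i}\big)\cdot\prod_iy_i^{h_i}\cdot z,\qquad b_i^*=z_ib_i\prod_jy_j^{C_{ij}},$$

so that $b_i^*c_i=-x_i'$. In $SL_2$ we have

$$e^{cf}e^{be}=e^{(b/d)e}\,e^{(cd)f}\,d^{-h},\qquad d=1+bc.$$

Apply this to each factor and move the torus elements to the right. This rescales the two parameters of each later factor, but preserves their product. Thus $L(b,c,y)$ is conjugate to $L(b',c',y')$, where

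$$b_i'c_i'=-x_i',\qquad y_i'=y_i(x)/(1-x_i').$$

The ratios $b_i'/b_i$ and $c_i'/c_i$ are units of $\mathbb K[[x]]$. So the substitution $(b,c)\mapsto(b',c')$ is an automorphism of $\mathcal N$ commuting with $z$. Since $L(b',c',y')$ is conjugate to $z$, we obtain $y'=y(x')$. This is (3.3), and Proposition 3.3 completes the proof. ∎

Let $L^0=L(b,c,y^0)$, where $y_i^0=\exp(\vartheta_i\bar S')$. It has coefficients in $\mathcal O_0$. By Lemma 4.1(2), it is conjugate over $\mathcal O_0$ to $e^Hz$, with

$$H=H_KK+\sum_{k\in\mathbb Z}H_k\zeta^k,\qquad H_k\in\mathfrak h\otimes\mathcal O_0[[b,c]].$$

**Proposition 4.3.** *We have $H_0=0$ and*

$$Q\,\partial_Q\varphi_0=-\sum_{k\ge1}(H_k,H_{-k})\Big|_{\varepsilon=0}.$$

*Proof.* Since $\vartheta_iQ=\delta_iQ$, the operator of Proposition 4.2 is $\exp\big(\varepsilon^{-1}(Q\partial_Q\bar\varphi)\,K\big)\,L^0$. So the normal form of $L^0$ is $-\varepsilon^{-1}(Q\partial_Q\bar\varphi)K$.

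We compute it a second time in the Heisenberg algebra. Put

$$H'=\sum_{k\ne0}H_k\zeta^k,\qquad V=\sum_{k\neq0}\frac{H_k\zeta^k}{e^{k\varepsilon}-1}.$$

Then $z(V)=V+H'$ and $[V,H']$ is central, so $e^Ve^{H'}e^{-z(V)}=e^{[V,H']/2}$. Conjugating $e^Hz$ by $e^V$ therefore gives the normal form

$$H_0+\Big(H_K+\frac12\sum_{k\ne0}\frac{k\,(H_k,H_{-k})}{e^{k\varepsilon}-1}\Big)K.$$

The two expressions agree by Lemma 4.1(1), so $H_0=0$. Multiply their $K$-components by $\varepsilon$ and set $\varepsilon=0$. ∎

### 4.2. The canonical shift

Set $\varepsilon=0$ and $K=0$. The automorphism $z$ becomes conjugation by $\exp a$, and $L^0$ becomes a loop in $G$:

$$L^0(\zeta)=g_+g_-\,t,\qquad g_\pm=\prod_{i\in I_\pm}e^{b_ie_i}e^{c_if_i}.$$

Here $t$ is a point of $T$, independent of $\zeta$ and congruent to $\exp a$ modulo $(x)$. The next lemma gives the known shape of the Toda curve [FM16, BB18, Bri20]. We include a uniform proof, because we need its exact normalisation.

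**Lemma 4.4.** *There are $w_j$ and $A_\pm$, independent of $\zeta$, such that*

$$\chi_j(L^0)=w_j+\delta_{j\bar k}\,(A_+\zeta+A_-\zeta^{-1}),\qquad A_+A_-=Q.$$

*Proof.* Put

$$\xi=\sum_{i\in I_+}\delta_i\bar\alpha_i=-\sum_{i\in I_-}\delta_i\bar\alpha_i.$$

The roots in each part are mutually orthogonal. So $(\xi,\bar\alpha_i)=\pm2\delta_i$ for $i\in I_\pm$, and $(\xi,\xi)=\sum_i\delta_i^2$. The relevant norms are as follows.

| | $A_{2r-1}$ | $D_\ell$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|
| $(\xi,\xi)$ | $2r$ | $4\ell-8$ | $24$ | $48$ | $120$ |
| $(\omega_{\bar k},\omega_{\bar k})$ | $r/2$ | $\ell-2$ | $6$ | $12$ | $30$ |

Thus $|\omega_{\bar k}|=|\xi|/2$. Every other fundamental weight is strictly shorter.

Consider an irreducible representation whose highest weight has length at most $|\xi|/2$. A term of the trace of $L^0$ goes from a weight $\mu$ to a weight $\mu'$ under $g_-$, and back under $g_+$. Its total weight in $\Lambda$ is some $k\delta$. The term is then proportional to $\zeta^k$, and $\mu-\mu'=k\xi$. Hence $k=0$, unless $k=\pm1$ and $\mu=-\mu'=\pm\xi/2$ is an extremal weight.

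Suppose that $\xi/2$ is extremal. Then so is $-\xi/2$, which is its image under the product of the reflections in $I_+$. Choose vectors $v_\pm$ of weights $\pm\xi/2$. They are the two ends of an irreducible module for each of the two products of $SL_2$'s. Write

$$\prod_{I_-}\frac{e_i^{\delta_i}}{\delta_i!}\,v_+=\kappa_-v_-,\qquad \prod_{I_+}\frac{e_i^{\delta_i}}{\delta_i!}\,v_-=\kappa_+v_+.$$

The corresponding divided powers of the $f_i$ invert these two maps. The terms with $k=1$ and $k=-1$ are therefore

$$\kappa_+\kappa_-\,b^\delta\,t^{\xi/2}\qquad\text{and}\qquad(\kappa_+\kappa_-)^{-1}c^\delta\,t^{-\xi/2}.$$

Their product is $(-1)^{\sum\delta_i}Q$. This equals $Q$, since $\sum\delta_i\equiv(\xi,\xi)$ is even.

Finally, $\xi/2$ is an integral weight, and we have just seen that the character with this extremal weight depends on $\zeta$. So some fundamental character depends on $\zeta$. By the bound above it can only be $\chi_{\bar k}$, and $\xi/2$ is an extremal weight of that representation. ∎

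**Theorem 4.5.** *We have $Q\,\partial_QF^{\rm inst}=-\mathcal E(a,Q)$. The coefficients of $F^{\rm inst}$ are holomorphic wherever $\exp a$ is regular, and the series converges near $Q=0$.*

*Proof.* By Proposition 4.3, $L^0(\zeta)$ is conjugate to $\exp\big(a+\sum_{k\ne0}H_k\zeta^k\big)$. The map $\chi\circ\exp$ is locally invertible at $a$. Lemma 4.4 therefore gives the identity of formal series

$$a+\sum_{k\neq0}H_k\zeta^k=X\big(w,\,A_+\zeta+A_-\zeta^{-1}\big).$$

Compare it with (2.3), using $A_+A_-=Q$. The constant term says that $a$ is the $A$-period at $(w,Q)$. The other terms give $H_{\pm k}=A_\pm^kX_k$ for $k\ge1$. Hence $(H_k,H_{-k})=Q^k(X_k,X_k)$.

Proposition 4.3 and Theorem 3.4 now give the formula near every admissible $a^0$. Such points are dense, and the remaining claims follow because $\mathcal E$ is holomorphic. ∎

## 5. Examples

Write $F^{\rm inst}=\sum F_kQ^k$. Let $X'$, $X''$, $X'''$ be the $\lambda$-derivatives of $X$ at $\lambda=0$, viewed as vector fields on $\mathfrak h$. Theorem 4.5 and (2.3) give, in all our types,

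$$F_1=-(X',X'),\qquad F_2=\tfrac12\,\partial_{X''}(X',X')-\tfrac12(X',X''')-\tfrac18(X'',X'').$$

In particular, $F_1=-g(e,e)$: the one-instanton term is minus the norm of the unit in the intersection form.

**Example 5.1** ($\mathfrak R=A_1$). Put $p=e^{-(\alpha,a)}$. Then

$$F_1=-\frac{2p}{(1-p)^2},\qquad F_2=-\frac{p^2(1+18p+p^2)}{4(1-p)^6}.$$

The first formula agrees with the direct evaluation of (2.6),

$$Z_1=\frac{1+q}{(1-q_1)(1-q_2)(1-qp)(1-q/p)}.$$

Expanding in $p$ and $Qp$ and removing multiple covers gives $-2,-4,-6,\dots$ in degree one and $0,-6,-32,\dots$ in degree two. These are the genus-zero Gopakumar–Vafa invariants of local $\mathbb P^1\times\mathbb P^1$.

**Example 5.2** ($\mathfrak R=D_\ell$). In orthonormal coordinates, put $s_i=2\cosh a_i$ and $P(s)=\prod_i(s-s_i)$. The shift (1.1) fixes $P(\pm2)$ and adds $\pm\lambda(s^2-4)$ to $P$. Hence

$$F_1=-\sum_{i=1}^{\ell}\frac{s_i^2-4}{\prod_{j\ne i}(s_i-s_j)^2}.$$

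## 6. Description of the dual periods

We first determine how $a^D_\gamma$ depends on $Q$, using a form of the Riemann bilinear relations. We then compute its limit as $Q\to0$.

### 6.1. Dependence on the instanton parameter

**Lemma 6.1.** *Let $r_j(v)=v-\beta_j(v)\alpha_j$, for $0\le j\le\ell$, be orthogonal affine reflections of $\mathfrak h$ whose roots $\alpha_j$ span $\mathfrak h$. If $r=r_0\cdots r_\ell$ has a fixed point, then the $r_j$ have a common fixed point.*

*Proof.* View affine maps of $\mathfrak h=\mathfrak h\times\{1\}$ as linear maps of $\mathfrak h\oplus\mathbb C$. Suppose that there is no common fixed point. Then the $\beta_j$ form a basis of the dual space, and so do the forms $\beta_j'=\beta_j\circ r_{j+1}\cdots r_\ell$. Since $1-r=\sum_j\alpha_j\otimes\beta_j'$, the map $1-r$ has rank $\ell$, and its kernel is a line.

The linear part of $r$ is orthogonal with determinant $(-1)^{\ell+1}$, so it fixes a non-zero vector. The kernel therefore lies in $\mathfrak h\times\{0\}$, and $r$ has no fixed point. ∎

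**Proposition 6.2.** *At fixed $a$, we have $Q\,\partial_Qa^D_\gamma=-\beta(a)-\partial_\alpha\mathcal E$.*

*Proof.* Let a dot denote $Q\partial_Q$ at fixed $a$ and $\zeta$. On $|\zeta|\ge|Q|^{1/2}$, the function

$$\dot X=\sum_j\dot w_j\,\frac{\partial X}{\partial w_j}+\frac Q\zeta\,\frac{\partial X}{\partial w_{\bar k}}$$

has linear monodromy in $W$. By Lemma 2.2, it has at worst inverse square-root singularities at the branch points, and it decays at infinity. By (2.3), the form $\dot X\,d\zeta/\zeta$ has a single-valued primitive near the boundary circle:

$$\Theta=\Theta_0+\sum_{k\ge1}\frac1k\Big(\dot X_k\,\zeta^k-Q^k(\dot X_k+kX_k)\,\zeta^{-k}\Big).$$

The monodromy of $\Theta$ around each of the $\ell+1$ branch points is an affine reflection. The product of these reflections is the monodromy at infinity, which fixes the finite limit $\Theta(\infty)$. By Lemmas 2.2(3) and 6.1, we can choose $\Theta_0$ so that $\Theta$ has linear monodromy. Then $(\alpha,\Theta(\zeta_\gamma))=0$.

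For $v\in\mathfrak h$, let $\partial_v$ be the derivative in $a$ at fixed $Q$ and $\zeta$. The form $(\Theta,\partial_vX)\,d\zeta/\zeta$ is single-valued. Its singularities at the branch points and at infinity are weaker than simple poles, and so are removable. Its integral over the boundary circle therefore vanishes:

$$(\Theta_0,v)=\sum_{k\ge1}Q^k(X_k,\partial_vX_k)=\tfrac12\,\partial_v\mathcal E.$$

Now differentiate (2.5). The integrand vanishes at $\zeta_\gamma$, so

$$\dot a^D_\gamma=-2\big(\alpha,\Theta(\sqrt Q)\big)-\beta\big(X|_{\zeta=\sqrt Q}\big).$$

We have $\Theta(\sqrt Q)=\Theta_0-\sum Q^{k/2}X_k$ and $X|_{\zeta=\sqrt Q}=a+2\sum Q^{k/2}X_k$. The two sums cancel, and the result follows. ∎

### 6.2. The perturbative term

Let $p=\beta(X)$, and let $\lambda_\gamma$ be the branch point at the end of $\gamma$. As $Q\to0$ along a ray, (2.5) gives $a^D_\gamma+\beta(a)\log Q\to2B$, where

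$$B(t)=\lim_{r\to0}\Big(\int_r^{\lambda_\gamma}p(t+\lambda e)\,\frac{d\lambda}\lambda+p(t)\log r\Big).$$

The next proposition combines Dubrovin's almost duality [Dub04] with the trigonometric formula for the dual product [RS07, BMS25]. We include a proof to fix the normalisation.

**Proposition 6.3.** *For $v,v'\in\mathfrak h$,*

$$\partial_v\partial_{v'}B=\frac12\sum_{\rho>0}(\rho,v)(\rho,v')(\rho,\alpha)\coth\frac{(\rho,X)}2.$$

*Proof.* Near $\lambda_\gamma$, the integral is half of a loop integral, so we may differentiate under the integral sign. The structure constants do not depend on $\lambda$, so $B$ solves (2.1). Since $Ep=0$, we also have

$$EB=-\int_0^{\lambda_\gamma}\partial_\lambda p\,d\lambda=p.$$

Put $v\star v'=E^{-1}\circ v\circ v'$. For any solution $f$ of (2.1), equation (2.2) gives

$$\nabla^2f(v,v')+(\nabla_{v\star v'}E)f=(v\star v')(Ef).$$

The left side is the Hessian of $f$ for a torsion-free connection. It vanishes for the components of $X$ and for $\sigma$, so this is the connection of $g$. Hence

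$$\partial_v\partial_{v'}B=c^*(v,v',\alpha),\qquad c^*(v,v',v'')=g(v\star v',v'').$$

The tensor $c^*$ is independent of $\sigma$, and its coefficients are rational functions on $T$. It is invariant under $W$ and under $X\mapsto-X$, since these preserve $e$, $E$ and $g$.

In canonical coordinates,

$$g=\sum_ig_i,\qquad g_i=\eta_{ii}\,\frac{du_i^2}{u_i},\qquad c^*=\sum_i g_i\,d\log u_i.$$

Near a generic point of a mirror $\tilde\beta=0$, one coordinate $u_j$ is $\tilde\beta^2$ times a unit, and the others are invariant under the reflection. So $g_j=\frac12d\tilde\beta^2$ on the mirror, and $c^*-d\tilde\beta^3/\tilde\beta$ is holomorphic. It follows that the coefficients of

$$D=c^*|_{\mathfrak h}-\frac12\sum_{\rho>0}(\rho,dX)^3\coth\frac{(\rho,X)}2$$

are Laurent polynomials on $T$.

Take $X=X^0+R\,\omega_{\bar k}$ and $\sigma=-R\,(\omega_{\bar k},\omega_{\bar k})$, with $X^0$ generic and $R\to+\infty$. The $\tilde\chi_j$ and their $X$-derivatives stay bounded, and $\det\mathcal U$ has a non-zero limit. By Theorem 2.1, $c^*=\eta(\mathcal U^{-2}v\circ v',v'')$ stays bounded, and hence so does $D$.

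Every exponent $\mu$ occurring in $D$ thus satisfies $(\mu,\omega_{\bar k})\le0$. The set of exponents is $W$-invariant, so $D$ is constant. A constant cubic form invariant under $X\mapsto-X$ is zero. ∎

**Theorem 6.4.** *Let $F$ be as in Theorem 1.2, and let $\beta=(\alpha,\cdot)-2\pi i m$ be the affine root vanishing along $\gamma$. Then*

$$a^D_\gamma-\partial_\alpha F-2\pi i m\log Q$$

*is an affine function of $a$, independent of $Q$.*

*Proof.* By Theorem 4.5 and Proposition 6.2, the difference is independent of $Q$. Letting $Q\to0$ shows that it equals

$$2B+\partial_\alpha\sum_{\rho\in\mathfrak R}\mathrm{Li}_3\big(e^{(\rho,a)}\big).$$

The third derivative of $\mathrm{Li}_3(e^s)+\mathrm{Li}_3(e^{-s})$ is $-\coth(s/2)$. By Proposition 6.3, all second derivatives of the difference vanish. ∎

## 7. Conclusion and Outlook

In types $D$ and $E$, the periods of the Dubrovin–Zhang Landau–Ginzburg model compute the five-dimensional prepotential of the Coulomb branch partition function at every instanton number. The canonical node is not put in by hand: the monopole formula does not mention it, and it appears only through the inequality in Lemma 4.4.

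Several questions remain.

1. To transfer our theorems to Uhlenbeck spaces, it would suffice to show that their characters equal (2.6). One would also like to derive from (3.1) the blow-up equations [NY05b, KS12] used in [BO22].
2. For non-simply laced groups, the monopole formula leads to a Q-system whose nodes evolve at different rates. The refactorisation of Proposition 4.2 does not apply to it as it stands.
3. For the generalised superpotentials of [PvG26], the curve $\lambda=\zeta+Q/\zeta$ has the shape of a type $A$ Seiberg–Witten curve with matter, with the movable poles as masses. It would be interesting to find a fermionic recursion for these curves, and to follow it through a pole collision.
4. Theorem 3.4 defines all the higher terms in the expansion in $\epsilon_1$ and $\epsilon_2$. For $\epsilon_1=-\epsilon_2$, they should be compared with topological recursion on the same curve.
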